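# Root lattices versus crystals: the fewest distances in dimensions 3, 4 and 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conway and Sloane proved that, for $n=3,4,5$, the root lattice $D_n$ has asymptotically the fewest distinct distances among lattices of given density. They conjectured that non-lattice arrangements do no better. We show that $D_n$ is the unique optimum among all periodic sets, and that it remains optimal among arbitrary subsets of periodic sets. The proof rests on a sharp inequality for distance sets in products of $p$-adic quadratic spaces.

## 1. Introduction

In [1] Conway and Sloane take up the problem of Erdős [3] of placing $N$ points in $\mathbb R^n$ so that they determine as few distances as possible. They conjecture (cf. [7, §1]) that for large $N$ an optimal set is part of a lattice of minimal *Erdős number*.

This invariant makes sense for sets other than lattices. Let $n\ge3$ and $X\subset\mathbb R^n$, and let $N_X(x)$ count the distinct squared distances in $X$ not exceeding $x$. Put
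$$\delta(X)=\limsup_{R\to\infty}\ \sup_z\frac{\#(X\cap B(z,R))}{\operatorname{vol}B(z,R)},\qquad F(X)=\liminf_{x\to\infty}\frac{N_X(x)}x .$$
If $0<\delta(X)<\infty$, the Erdős number of $X$ is the similarity invariant
$$E(X)=F(X)\,\delta(X)^{-2/n}.$$

Let $D_n$ be the lattice of integer vectors with even coordinate sum, so that $D_3$ is the face-centred cubic lattice. It is shown in [1] that for $n=3,4,5$ the minimum of $E$ over lattices is attained by $D_n$, with
$$E(D_3)=\tfrac{11}{24}4^{1/3},\qquad E(D_4)=\tfrac12 4^{1/4},\qquad E(D_5)=\tfrac12 4^{1/5}.$$
(The planar lattice problem was settled by Moree and Osburn [7].) The counterpart for infinite sets of the Conway–Sloane conjecture is therefore the following.

**Conjecture 1.** *For $n=3,4,5$ and every $X\subset\mathbb R^n$ with $0<\delta(X)<\infty$ we have $E(X)\ge E(D_n)$.*

Table 1 lists some familiar structures in three dimensions.

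| $X$ | $F(X)$ | $\delta(X)$ | $E(X)$ |
|---|---|---|---|
| face-centred cubic | $11/24$ | $1/2$ | $0.7276$ |
| $A_2\oplus A_1$ | $7/16$ | $6^{-1/2}$ | $0.7950$ |
| cubic | $5/6$ | $1$ | $0.8333$ |
| body-centred cubic | $1/3$ | $1/4$ | $0.8399$ |
| diamond | $23/96$ | $1/8$ | $0.9583$ |

*Table 1: Erdős numbers of some crystals*

For arbitrary finite sets, Tidor, Yu and Zakharov [15] obtained $N^{2/3-o(1)}$ distances in $\mathbb R^3$, and the preprint [11] gives $c_nN^{2/n}$ for every $n\ge3$. These results do not identify the best constant. Magyar [6] showed that the squared distances of a dense subset of $\mathbb Z^n$, $n\ge5$, include all large multiples of some square. See [12] for related density questions.

Call a set *periodic* if it is a finite union of translates of a lattice of full rank. The lattice, the translation vectors and their number are unrestricted. We prove Conjecture 1 for all such sets and all their subsets.

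**Theorem 1.** *Let $n\in\{3,4,5\}$ and let $X$ be a subset of a periodic set in $\mathbb R^n$, with $\delta(X)>0$. Then $E(X)\ge E(D_n)$. If $X$ is periodic, equality holds if and only if $X$ is similar to $D_n$.*

In $\mathbb R^3$ this covers every crystal with any pattern of vacancies, and every Barlow packing, periodic or not. A set with integral squared distances lies in a translate of a lattice, so we also obtain:

**Corollary 1.** *Suppose that the squared distances of $X\subset\mathbb R^3$ lie in a set of integers of lower density $s$. Then $\delta(X)\le\frac12(24s/11)^{3/2}$, and $D_3$ attains this bound.*

We do not prove the conjecture for finite sets, nor Conjecture 1 for sets such as quasicrystals.

Like the proof in [1], ours is local. Its Fourier step adapts the method of Iosevich and Rudnev [5], which has also been used over $\mathbb Z/p^r\mathbb Z$ (see [13] and its references). That step alone loses a constant factor at small primes. We recover it by a descent, and by locating points through their distances to two fixed points, a device going back to Moser [8]. The ergodic reduction is in the spirit of [4].

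## 2. Preliminaries

From now on $n\in\{3,4,5\}$, $\theta=2/n$ and $\rho_n=2E(D_n)$. Thus $\rho_3=1.4551\ldots$, $\rho_4=\sqrt2$ and $\rho_5=4^{1/5}$.

Let $(V,q)$ be a non-degenerate quadratic space of dimension $n$ over $\mathbb Q_p$, and put $\langle x,y\rangle=q(x+y)-q(x)-q(y)$. Determinants and duals refer to this bilinear form. We write $|\cdot|$ both for the absolute value of $\mathbb Q_p$ and for its Haar measure, with $|\mathbb Z_p|=1$. Fix an additive character $\psi$ with kernel $\mathbb Z_p$. On $V$ we use the self-dual measure, given on lattices by $\mu(\Lambda)=|\det\Lambda|^{1/2}$.

A *pair* consists of non-empty compact open sets $A,B\subset V$ of equal measure. We denote this measure simply by $\mu$, and put $\Delta=q(A-B)$. Given two compact open sets of different measures, the larger can always be shrunk to form a pair. *Rescaling* means replacing $q$ by $tq$. It multiplies both $|\Delta|$ and $\mu^\theta$ by $|t|$.

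A lattice is *even* if $q$ is integral on it. If $q(A-A)\subset\mathbb Z_p$, then $A-A$ spans an even lattice. More generally,
$$q(x-y)=q(x-y_0)+q(x_0-y)-q(x_0-y_0)-\langle x-x_0,y-y_0\rangle. \tag{1}$$
Hence, if $\Delta$ lies in one coset of $\mathbb Z_p$, the lattices $M,M'$ spanned by $A-A$ and $B-B$ satisfy
$$M'\subset M^*,\qquad \mu(M)\mu(M')\le1. \tag{2}$$

Call $V$ *good* if some rescaling contains an even unimodular lattice. For odd $n$, call $V$ *split* if its Witt index is $(n-1)/2$. For $n=3$, non-split means anisotropic. We use the standard theory of quadratic forms [10]. In particular, in an anisotropic space the set $\{v:q(v)\in\mathbb Z_p\}$ is the unique maximal even lattice.

**Lemma 1.** *Let $V$ be a positive definite space of dimension $n$ over $\mathbb Q$.*

a) *If $n$ is odd, some $V_p$ is non-split. For such $p$, every even lattice in every rescaling of $V_p$ has determinant divisible by $2p$.*

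b) *If $n=4$, one of the following holds:*

- (i) *$V_2$ is anisotropic;*
- (ii) *$V_3$ is anisotropic, or $V_p$ is not good for some $p\ge5$;*
- (iii) *$\det V$ has odd $2$-adic valuation;*
- (iv) *neither $V_2$ nor $V_3$ is good.*

*Proof.* a) The even Clifford algebra is ramified at infinity, hence at some prime $p$, and there $V_p$ is non-split. An even lattice of odd rank has determinant $2d$ with $d$ integral. If $d$ is a unit, its reduction is a smooth quadric and Hensel's lemma shows that the space is split.

b) Let $d>0$ be the discriminant of $\mathbb Q(\sqrt{\det V})$. If $d=1$, then $V$ is similar to the norm form of a definite quaternion algebra. It is then anisotropic, and so not good, at some prime. If $d>1$, then $V_p$ is not good for $p\mid d$, and either a prime $p\ge5$ divides $d$ or $d\in\{8,12,24\}$. □

## 3. A related $p$-adic inequality

Products of local spaces carry product measures, and $q$ acts on them componentwise.

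**Theorem 2.** *Let $V$ be a positive definite space of dimension $n$ over $\mathbb Q$. Let $S$ be a finite set of primes containing $2$ and all $p$ for which $V_p$ is not good. Every non-empty compact open $A\subset\prod_{p\in S}V_p$ satisfies*
$$|q(A-A)|\ge\rho_n\,\mu(A)^\theta .$$
*If equality holds, then $A$ is a product of cosets of lattices $\Lambda_p$, and after a rescaling each $\Lambda_p$ is even with $|\det\Lambda_p|_p=|4|_p$.*

To deduce Theorem 1 we need two lemmas, which are proved in Section 9. On $\mathbb R^n$ we take $q(x)=\|x\|^2/2$, and we write $e(t)=e^{2\pi it}$.

**Lemma 2.** *Let $L\subset\mathbb R^n$ be a lattice and $t\in\mathbb R^n$. Unless $L$ is similar to an even lattice and $t\in\mathbb QL$, we have*
$$\#\{(v,v')\in L^2:\ \|v\|,\|v'\|\le R,\ \|v+t\|=\|v'+t\|\}=o(R^{2n-2}).$$

**Lemma 3.** *Let $\Lambda\subset\mathbb R^n$ be an even lattice with profinite completion $\overline\Lambda$. Let $\gamma(u)=\int e(\xi\cdot u)\,d\nu(\xi)$ for $u\in\Lambda$, where $\nu$ is a finite positive measure on $\mathbb R^n/\Lambda^*$. Let $\gamma_0$ be the contribution of the torsion points, regarded as a continuous function on $\overline\Lambda$. Suppose that $\gamma_0\ge0$, and that $\gamma_0>0$ on a compact open set $U$. Then $\{q(u):\gamma(u)\ne0\}$ has lower density at least the Haar measure of $q(U)\subset\widehat{\mathbb Z}$.*

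**Proposition 1.** *Theorem 2 implies Theorem 1.*

*Proof.* Let $X\subset\bigcup_i(L+t_i)$, a finite disjoint union, and assume $E(X)<\infty$. By the correspondence principle there is an ergodic $L$-invariant random set $\omega$ in the orbit closure of $X$ with
$$\sum_i\mathbb P(t_i\in\omega)\ge\delta(X)\operatorname{covol}L.$$
We have $\omega-\omega\subset X-X$. Discard the $t_i$ of probability zero, and translate so that $t_1=0$.

By the mean ergodic theorem, the average of $\mathbb P(0\in\omega,\ t_i+v\in\omega)$ over $\|v\|\le R$ has a positive limit. Hence $t_i+v\in X-X$ for $\gg R^n$ of these $v$. If the estimate of Lemma 2 held for some $t_i$, Cauchy's inequality would give $F(X)=\infty$. After a dilation, $\Lambda=L+\sum\mathbb Zt_i$ is therefore an even lattice.

Averaging over $\Lambda/L$ makes $\omega$ invariant and ergodic under $\Lambda$, with $\mathbb P(0\in\omega)\ge\delta(X)\operatorname{covol}\Lambda$. The function $\gamma(u)=\mathbb P(0,u\in\omega)$ is positive definite. The events invariant under some $k\Lambda$ generate a factor which, by ergodicity, is a rotation on a quotient of $\overline\Lambda$. The conditional probability of $0\in\omega$ on this factor lifts to a function $h:\overline\Lambda\to[0,1]$, and
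$$\gamma_0(u)=\int h(z)h(z+u)\,dz.$$

Since $\prod_p\mu(\Lambda_p)=1/\operatorname{covol}\Lambda$, we have $\mu\{h>0\}\ge\delta(X)$. Given $\epsilon>0$, let $A$ be the union of the cosets of $k\overline\Lambda$ in which $\{h>0\}$ has relative measure greater than $1/2$. For suitable $k$ we have $\mu(A)\ge\delta(X)-\epsilon$. Moreover $\gamma_0>0$ on $A-A$.

For $p\nmid2k\det\Lambda$ we have $\mu(\Lambda_p)=1$ and $q(\Lambda_p)=\mathbb Z_p$, so these primes may be ignored. Lemma 3 and Theorem 2 give
$$2F(X)\ge|q(A-A)|\ge\rho_n(\delta(X)-\epsilon)^\theta,$$
which proves the inequality.

If $X$ is periodic, we may take $X=\bigcup(L+t_i)$, let $A$ be its closure in $\overline\Lambda$, and put $\epsilon=0$. In case of equality, Theorem 2 shows that $X$ is a lattice. Up to units, the local rescalings are realised by one positive rational number, so $X$ is similar to an even lattice of determinant $4$. Such a lattice attains Hermite's constant. It is thus $D_n$, by the uniqueness of the densest lattice in dimensions $3,4,5$ [2]. □

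## 4. The toolbox

Our first lemma allows primes to be added one at a time. Its proof is the level set argument familiar from the Prékopa–Leindler inequality.

**Lemma 4.** *Let $W$ be a finite product of local spaces in which $|q(A-A)|\ge\rho\,\mu(A)^\theta$ for all compact open $A$. Suppose that $|\Delta|\ge\beta\mu^\theta$ for all pairs in $V_p$. Then every non-empty compact open $C\subset W\times V_p$ satisfies*
$$|q(C-C)|\ge\rho\beta\,\mu(C)^\theta.$$
*If equality holds, it also holds for the projection of $C$ to $W$, and any two non-empty fibres form a pair for which equality holds.*

*Proof.* Let $m(x)$ be the measure of the fibre above $x\in W$. Let $m_1>\dots>m_r$ be its positive values, and put $m_{r+1}=0$ and $A_i=\{m\ge m_i\}$. Above each point of $q(A_i-A_i)$, the fibre of $q(C-C)$ has measure at least $\beta m_i^\theta$. By Minkowski's inequality in $L^{1/\theta}$,
$$|q(C-C)|\ge\rho\beta\sum_i(m_i^\theta-m_{i+1}^\theta)\mu(A_i)^\theta\ge\rho\beta\,\|m^\theta\|_{1/\theta}=\rho\beta\,\mu(C)^\theta.$$
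Equality forces $r=1$ and equality for $A_1$. Fibres are locally constant, and $q$ maps non-empty open sets to sets of positive measure. So equality must also hold for each pair of fibres. □

Call a non-zero finite positive measure $\sigma$ on $\mathbb Q_p$ *admissible* if
$$|\widehat\sigma(t)|\le|t|^{-n/2}\quad(t\ne0),\qquad\text{where }\widehat\sigma(t)=\int\psi(t\lambda)\,d\sigma(\lambda).$$
We write $\mu$ for its mass and $\Delta$ for its support.

A pair gives such a measure, with the same $\mu$ and $\Delta$: push the measure of $A\times B$ forward by $q(x-y)$ and divide by $\mu$. Indeed,
$$\psi(tq(x-y))=\psi(tq(x))\,\psi(tq(y))\,\psi(-t\langle x,y\rangle),$$
and the last kernel has norm $|t|^{-n/2}$ on $L^2(V)$ by Plancherel's theorem. Any admissible measure can be rescaled, by dilating it by $t$ and multiplying it by $|t|^{n/2}$.

Put
$$P=p^{n/2-1},\qquad b=\frac{1-1/p}{P-1},\qquad\eta=\frac{1-1/p}{pP^2-1},\qquad K=\frac1{b+\eta/b}.$$
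Direct calculation gives
$$\frac PK\le1+\frac1p\ \ (n\ge4),\qquad\frac PK<1.12\ \ (n=5,\ p=2),\qquad\frac PK<1.57\ \ (n=3,\ p\ge5). \tag{3}$$
Call a coset of $\mathbb Z_p$ *heavy* if its mass exceeds $b$. Let $f$ be the number of heavy cosets and $Z$ the total mass of the others.

**Lemma 5.** *Let $\sigma$ be admissible.*

a) *Every heavy coset lies in $\Delta$, and if $Z>0$ then*
$$|\Delta|\ge f+\frac Z{\min(Z,b)+\min(b,\eta/Z)}\ge f+KZ.$$

b) *The mass outside any one coset of $\mathbb Z_p$ is at least $(1-1/p)(\mu-1)$.*

c) *If $p$ is odd, $\mu\ge2$ and $f=2$, then $Z\ge(1-2/p)(\mu-2)$. For $p\ge5$ the inequality is strict.*

d) *Given $\mu_*>0$, we can rescale so that $\tau=(\mu/\mu_*)^\theta$ satisfies $\tau<K\mu$ and $\tau\le(P/(K\mu_*))^{2/(n-2)}$.*

*Proof.* a) As $\widehat\sigma$ is integrable, $\sigma$ has a continuous density $g$. If $z(\lambda)$ is the mass of $\lambda+\mathbb Z_p$, then
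$$z(\lambda)=\int_{|t|\le1}\widehat\sigma(t)\psi(-t\lambda)\,dt, \tag{4}$$
and $g-z$ is the same integral over $|t|>1$. Summing geometric series gives $|g-z|\le b$ and $\int(g-z)^2\le\eta$. In particular $g>0$ on heavy cosets.

Over the remaining cosets we have $\int z^2\le Z\min(Z,b)$ and $\int(g-z)^2=\int g(g-z)\le bZ$. Cauchy's inequality yields the first bound. Its denominator is at most $b+\eta/b$. This is clear for $Z\le\eta/b$ and for $Z\ge b$, and in between it follows from the convexity of $Z+\eta/Z$.

b) In (4), the range $|t|<1$ contributes $\sigma(\lambda+p^{-1}\mathbb Z_p)/p\le\mu/p$. The range $|t|=1$ contributes at most $1-1/p$.

c) Add (4) for representatives $\lambda_1,\lambda_2$ of the heavy cosets, and apply Cauchy's inequality on $|t|=1$. Their total mass is at most
$$\frac{2\mu}p+\sqrt{(1-1/p)(2-4/p)}\quad\text{if }|\lambda_1-\lambda_2|=p,\qquad\frac\mu p+\sqrt2\,(1-1/p)\quad\text{otherwise}.$$
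Both expressions are at most $2\mu/p+2-4/p$, and strictly less for $p\ge5$.

d) Put $\tau_0=(K\mu_*)^{-2/(n-2)}$ and rescale so that $\tau_0<\tau\le p\tau_0$. □

**Lemma 6.** *Consider a finite graph with a loop and a weight $w_x\ge0$ at each vertex. Suppose that the common neighbours of any two distinct adjacent vertices form a clique. Let $\varepsilon=\sum w_xw_y$, summed over ordered non-adjacent pairs, and let $v$ be the weight outside a heaviest clique. Then $v^2\le2\varepsilon$. If the total weight is $1$ and $\varepsilon\le1/8$, then $v^2\le8\varepsilon/7$.*

*Proof.* By homogeneity assume that the total weight is $1$. Let $d_y$ be the weight of the non-neighbours of $y$, so that $\varepsilon=\sum w_yd_y$. Choose $x$ with $d=d_x$ minimal.

If $d\ge v/2$, then $\varepsilon\ge v/2$. Otherwise note that the neighbours $y\ne x$ of $x$ have total weight at least $v-d$, and that each satisfies $d_y\ge v-d$ by hypothesis. Hence
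$$\varepsilon\ge d+(v-d)(v-2d)\ge v^2-\tfrac18\max(0,3v-1)^2.$$
In both cases $\varepsilon\ge v^2/2$, and $\varepsilon\ge7v^2/8$ if $v\le1/2$. The latter condition holds when $\varepsilon\le1/8$. □

## 5. On the distance set at an arbitrary prime

**Lemma 7.** *Let $\sigma$ be admissible. If $(p,n)=(2,3)$, then $|\Delta|\ge\frac67\mu^\theta$. Otherwise $|\Delta|\ge\mu^\theta$, with equality only if $\Delta$ is a ball, and every ball $J$ satisfies*
$$|\Delta\cap J|\ge\min(|J|,\sigma(J)^\theta). \tag{5}$$

*Proof.* Put $\tau=\mu^\theta$. For $(p,n)=(2,3)$, rescale so that $1/2<\tau\le1$. The density of $\sigma$ satisfies $\int g^2\le\mu^2+1/6$. Hence $\tau/|\Delta|\le\tau+1/(6\tau^2)\le7/6$.

Next let $(p,n)\ne(2,3),(3,3)$, and rescale by Lemma 5d with $\mu_*=1$. By (3) we have $K>1$ and $\tau<5/2$, and even $\tau\le3/2$ if $n\ge4$.

- If $f=0$, then $|\Delta|\ge K\mu>\tau$.
- If $f=1$ and $\tau\ge1$, then $Z\ge(1-1/p)(\tau^{n/2}-1)\ge\tau-1$. So $|\Delta|>\tau$, unless $Z=0$ and $\tau=1$.
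- If $f=2$ and $\tau\ge2$, then $n=3$, $p\ge5$ and $K>1.4$. So $|\Delta|\ge2+1.4\cdot\frac35(2^{3/2}-2)>5/2$.

In all other cases $|\Delta|\ge f>\tau$.

For $(p,n)=(3,3)$ we have $b<0.911$, $b+\eta<1$ and $0.997<K<1$. Rescale so that $1\le\tau<3$. Again we need only treat $f\le\tau$.

- If $f=0$, then $|\Delta|\ge\mu/(b+\eta)>\tau$.
- If $f=1$, then $Z\ge\frac23(\tau^{3/2}-1)\ge\tau-1$. For $Z=0$ we get $\tau=1$, and $\Delta$ is a ball. For $0<Z\le0.08$ we get $|\Delta|\ge1+Z/(Z+b)>\tau$. For $Z>0.08$ we have $KZ>0.079$, which suffices if $\tau\le1.079$. For larger $\tau$ we have $Z\ge1.01(\tau-1)$, so $KZ>\tau-1$.
- If $f=2$, note that $K(\tau^{3/2}-2)/3-(\tau-2)$ decreases on $[2,3]$ and is positive at $3$.

It remains to prove (5). For $|t|>1/|J|$, the transform of $\sigma|_J$ is an average, with phases, of values $\widehat\sigma(t')$ with $|t'|=|t|$. For smaller $|t|$ it is bounded by $\sigma(J)$. Hence $\sigma|_J$, multiplied if necessary by a constant reducing its mass to $|J|^{n/2}$, is zero or admissible. Now apply the first part. □

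**Proposition 2.** *Every pair satisfies $|\Delta|\ge\frac67\mu^\theta$, and $|\Delta|\ge\mu^\theta$ unless $(p,n)=(2,3)$. If $p$ is odd and $|\Delta|=\mu^\theta$, then $A=B$ is a coset of a lattice which is unimodular after rescaling.*

*Proof.* Only the last assertion is left. Rescale so that $\Delta$ is a coset of $\mathbb Z_p$ and $\mu=1$. By (2), $A=x_0+M$ and $B=y_0+M^*$. For $x\in M$, both numbers $q(x)\pm\langle x_0-y_0,x\rangle$ are integral. Hence $M\subset M^*$ and $x_0-y_0\in M^*$. Since $\mu(M)=1$, we get $M=M^*$ and $A=B$. □

Larger constants $\rho$ will be obtained by descent. Define the *excess* of a pair as $|\Delta|-\rho\mu^\theta$. A *reduction* is a pair of subsets whose distance set has smaller diameter and whose excess is not larger. It is *strict* if the excess is smaller. When $A=B$ we only use reductions with $A'=B'$.

Along an infinite chain of reductions $|\Delta|\to0$, so $\mu\to0$ by Proposition 2, and the excess tends to $0$. Thus, *if every pair has non-negative excess or a reduction, then every pair has non-negative excess*. A pair with a strict reduction then has positive excess.

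## 6. On the prime 2 in dimensions 3 and 4

**Proposition 3.** *Let $p=2$, $n\in\{3,4\}$ and $A=B$.*

a) *If $n=3$ and $V$ is split, then $|\Delta|\ge2^{1/3}\mu^\theta$.*

b) *If $n=4$ and $V$ is not good, then $|\Delta|\ge\rho_4\mu^\theta$. If $\det V$ has odd valuation, then $|\Delta|\ge8^{1/4}\mu^\theta$.*

c) *If $V$ is anisotropic, then $|\Delta|\ge\rho_n\mu^\theta$. In case of equality, $A$ is a coset of a lattice which after rescaling is even, with determinant $4$ times a unit.*

*Proof.* Let $\rho$ be the asserted constant and $T=\rho\mu^\theta$. For a subset $A'$ we denote the corresponding quantities by primes. Normalise so that $0\in A$ and $\Delta\subset\mathbb Z_2$ contains a unit.

Suppose first that $\langle x,y\rangle$ is even for all $x,y\in A$. The parity of $q$ splits $A$ into non-empty parts $A',A''$, with measures $\mu'\ge\mu''$. Distances within a part are even, and distances between the parts are odd. By Proposition 2, $|\Delta|\ge|\Delta'|+\frac67(\mu'')^\theta$. On the other hand, concavity gives
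$$T-T'\le\rho(2^\theta-1)(\mu'')^\theta<0.855\,(\mu'')^\theta .$$
So $A'$ is a strict reduction.

Otherwise two elements of $A$ span a unimodular plane $\Pi$. Let $\Lambda=\Pi\perp W$ be a maximal even lattice containing $A$. The lattice $W$ has rank $1$, or has rank $2$ and is not unimodular. Hence $\langle W,W\rangle\subset2\mathbb Z_2$, and $W_0=\{w\in W:q(w)\text{ even}\}$ is a subgroup of index $1$ or $2$. Put $H=2\Pi+W_0$ and $G=\Lambda/H$. Then $G$ has order $4$ or $8$, and the parity of $q$ is defined on $G$.

Let $a_g$ be the relative measure of $A$ in the class $g\in G$. The occupied classes have at least three different images in $\Pi/2\Pi$. Let $\varphi_0,\varphi_1$ be the relative measures of $\Delta$ in the even and the odd $2$-adic integers, so that $|\Delta|=(\varphi_0+\varphi_1)/2$. We claim that occupied classes $g,g',g''$ with distinct images satisfy
$$a_g\le\varphi_{q(g-g')}\,\varphi_{q(g-g'')}, \tag{6}$$
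with indices taken modulo $2$.

To see this, fix $x'\in A\cap g'$ and $x''\in A\cap g''$. Write the points of $g$ as $y=y_0+w+2u$, with $w\in W_0$ and $u\in\Pi$. Then
$$q(y-x')=q(y_0+w-x')+2\big(\langle u,y_0-x'\rangle+2q(u)\big),$$
and likewise for $x''$. The two linear forms in $u$ are independent modulo $2$, so the two bracketed expressions define a measure preserving bijection $\Pi\to\mathbb Z_2^2$. Hence $(q(y-x'),q(y-x''))$ is uniformly distributed on a product of two classes modulo $2$. It lies in $\Delta^2$ whenever $y\in A$, which proves (6).

We first treat a) and b). Write $T=(\mu/\mu_*)^\theta$, where $\mu_*$ is $2^{-1/2}$, $1/2$ or $8^{-1/2}$. In each case $\mu(\Lambda)\le\mu_*$, so $\kappa=\mu(H)/\mu_*\le1/\#G$. If $n=3$ and $\#G=4$, then $4\mid\det\Lambda$ and $\kappa\le\sqrt2/8$. We have
$$T=\Big(\kappa\sum a_g\Big)^\theta\le\Big(\frac1{\#G}\sum a_g\Big)^{1/2}.$$
Choose $g$ with $a=a_g$ maximal. Call an occupied class a *neighbour* if its image in $\Pi/2\Pi$ differs from that of $g$.

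*Case 1: $q(g-g')$ takes both parities on neighbours.* Both parities are then taken by two neighbours with distinct images. By (6), $|\Delta|\ge\sqrt{\varphi_0\varphi_1}\ge\sqrt a\ge T$.

In the other cases there is at most one neighbour with any given image. So there are at most three neighbours. If $\#G=8$, there is also one further class $\bar g$ with the same image as $g$.

*Case 2: $q(g-g')$ is odd for all neighbours.* By (6), $\varphi_1\ge\sqrt a$. Take $A'=A\cap g$. The number $N$ of occupied classes is at most $4$ if $\#G=4$, and at most $5$ if $\#G=8$. Hence
$$T-T'\le\kappa^\theta(N^\theta-1)a^\theta\le\tfrac12\sqrt a\le|\Delta|-|\Delta'|.$$
Indeed, for $\#G=4$ and $8$ respectively, the coefficient $\kappa^\theta(N^\theta-1)$ is at most $0.479$ and $0.482$ when $n=3$, and at most $1/2$ and $0.438$ when $n=4$. So $A'$ is a reduction.

*Case 3: $q(g-g')$ is even for all neighbours.* The distance between two distinct neighbours is then odd. By (6), $a\le\varphi_0^2$, each neighbour has density at most $\varphi_0\varphi_1$, and $a_{\bar g}\le\varphi_1^2$. If $\#G=4$, there are only two neighbours, since the remaining class is at odd distance from $g$. So $T^2$ is at most
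$$\tfrac14(\varphi_0^2+2\varphi_0\varphi_1)\qquad\text{or}\qquad\tfrac18(\varphi_0^2+3\varphi_0\varphi_1+\varphi_1^2).$$
Both are at most $|\Delta|^2$. This proves a) and b).

Now let $V$ be anisotropic. By Hensel's lemma $q$ is odd on every vector of $\Lambda$ with non-zero image in $\Pi/2\Pi$. Hence $\#G=4$, and we are in Case 2.

For $n=4$ the inequality is part of b). Equality forces $\mu(\Lambda)=1/2$, $\varphi_1=\sqrt a$, and $a_g=a$ for all four classes. The odd integers then have $\sigma$-mass $3a/8$, so (5) gives $\sqrt a/2\ge\min(1/2,\sqrt{3a/8})$. Thus $a=1$ and $A=\Lambda$.

For $n=3$ the anisotropic space is unique up to rescaling. Up to a unit factor in $q$, its maximal lattice is $D_3\otimes\mathbb Z_2$, or $\mathbb Z_2^3$ with the form $x^2+y^2+z^2$. Only the first contains a unimodular plane. By the three squares theorem it omits exactly the sets $4^j(14+16\mathbb Z_2)$, so $|q(H)|=5/12$. Also $T=\frac{11}{12}(\frac14\sum a_g)^{2/3}$.

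If $a\le1/2$, then $A'=A\cap g$ is a strict reduction, because
$$T-T'\le\tfrac{11}{12}(1-4^{-2/3})a^{2/3}<0.493\sqrt a.$$
If $a>1/2$, then $A-A\supset H$, and
$$|\Delta|\ge\tfrac5{12}+\tfrac12\sqrt a\ge\tfrac{11}{12}a^{2/3}\ge T,$$
with equality only if $A=\Lambda$. □

## 7. On the remaining local spaces

**Proposition 4.** *If $n=3$, $p$ is odd and $V$ is anisotropic, then every pair satisfies $|\Delta|\ge1.16\,\mu^{2/3}$.*

*Proof.* After rescaling and possibly exchanging $A$ and $B$, each of them lies in a coset of $\Lambda=\{q\in\mathbb Z_p\}$, and $q(x-x')$ is a unit for some $x,x'\in A$. In an orthogonal basis of $\Lambda$, the coefficients of $q$ have valuations $(0,0,1)$ or $(0,1,1)$. Call these types I and II. Then $\mu(\Lambda)$ is $p^{-1/2}$ or $p^{-1}$, respectively.

The plane $(x-x')^\perp$ is similar to the norm form of a quadratic field, ramified in type I and unramified in type II. The image of its measure under $q$ has a constant density $C$ on the non-zero values taken. Comparing the measures of the units and of their norms gives $C=2/\sqrt p$ in type I and $C=1+1/p$ in type II.

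The function $q(y-x)-q(y-x')$ is a measure preserving coordinate along $x-x'$. So $y\mapsto(q(y-x),q(y-x'))$ sends the measure of $V$ to a measure of density at most $C$. This map sends $B$ into $\Delta^2$, whence $\mu\le C|\Delta|^2$.

Put $a=\mu/\mu(\Lambda)$ and $r=|\Delta|/\mu^{2/3}$. We have shown that
$$r^2\ge\frac{p^{2/3}}{2a^{1/3}}\quad\text{(type I)},\qquad r^2\ge\frac{p^{4/3}}{(p+1)a^{1/3}}\quad\text{(type II)}.$$
This gives $r\ge1.16$ for $a\le1/2$, except in type I with $p=3$, where it does so for $a\le0.4$.

On a coset $v+\Lambda\ne\Lambda$, the normalised distribution of $q$ has density at most $1$. Indeed, some coordinate $v_i$ is non-integral, and the corresponding term of $q$ maps $v_i+\mathbb Z_p$ onto a ball by a similarity of ratio at least $1$.

If $a>1/2$, then $A-B$ is a whole coset of $\Lambda$, so $|\Delta|\ge|q(\Lambda)|$. The space omits a single square class. It follows that $|q(\Lambda)|$ equals $1-1/(2p+2)$ in type I and $1-p/(2p+2)$ in type II. In both cases $r\ge1.26$.

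There remains type I with $p=3$ and $0.4<a\le1/2$. Kneser's theorem [14, Theorem 5.5] implies that two equally large subsets of a finite abelian group have a difference set at least $3/2$ times as large, unless that difference set is a coset. As $\Lambda$ has no open subgroup of index $2$, the set $A-B$ has relative measure at least $3a/2$ in its coset of $\Lambda$. The distribution of $q$ on $\Lambda$ has density at most $4/3$, since this holds for its unimodular plane. Hence $|\Delta|\ge9a/8$ and $r\ge\frac98(3a)^{1/3}>1.19$. □

**Proposition 5.** *We have $|\Delta|\ge(\mu/\mu_*)^\theta$ in the following cases.*

a) *$n=5$, $p=2$ and $A=B$, with $\mu_*=2^{-1/2}$ if $V$ is split and $\mu_*=1/2$ otherwise. If $V$ is non-split, equality implies the same conclusion as in Proposition 3c.*

b) *$n=4$, $A=B$ and $\mu_*=1/2$, where $p\ge5$ and $V$ is not good, or $p=3$ and $V$ is anisotropic. Here the inequality is strict.*

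c) *$n=5$, $p$ is odd, $V$ is not good, the pair is arbitrary and $\mu_*=2/3$.*

*Proof.* **Step 1.** We show that $\mu\le\mu_*$ whenever $\Delta$ lies in one coset of $\mathbb Z_p$, with strict inequality in b).

In a) and b), $A-A$ spans an even lattice. In a) its determinant is divisible by $2$, and by $4$ if $V$ is non-split. In b) it is divisible by $p\ge5$ or by $9$. This proves the claim in these cases.

In c), take $M,M'$ as in (2). If either is even, then $\mu\le p^{-1/2}<2/3$. Otherwise fix $x_0\in A$ and $y_0\in B$. The polynomial $\langle x_0-y_0,x\rangle+q(x)$ on $M$ has a non-integral coefficient, yet is integral on $A-x_0$. Clearing denominators shows that $A-x_0$ lies in the zero set of a non-zero polynomial of degree at most $2$ modulo $p$. Hence $\mu\le(2/p)\mu(M)$. The same holds for $M'$, and (2) gives $\mu\le2/p$.

Now rescale so that the smallest ball $J$ containing $\Delta$ has measure $1$. Let $J'$ be its sub-ball of measure $1/p$ of largest mass, and write $\sigma(J')=(1-\varepsilon)\mu$. Then $\varepsilon>0$. Put $\varepsilon_0=1/8$, except that $\varepsilon_0=1/4$ in b) with $p=3$, and $\varepsilon_0=1/64$ in c).

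**Step 2.** If $\varepsilon<\varepsilon_0$, we find a strict reduction.

Lemma 5b at the next scale gives $\varepsilon p^{n/2}\mu\ge(p^{n/2}\mu-1)/2$, whence $\varepsilon p^{n/2}\mu\le\varepsilon/(1-2\varepsilon)<1$. So (5), applied to the other sub-balls, yields $|\Delta\setminus J'|\ge(\varepsilon\mu)^\theta$. It therefore suffices to find a pair of subsets of measure $(1-v)\mu$, with distances in $J'$, such that
$$\ell(v):=\mu_*^{-\theta}\big(1-(1-v)^\theta\big)<\varepsilon^\theta. \tag{7}$$
Note that $\ell$ is convex and $\ell(0)=0$.

In a) and b), translate $A$ into the even lattice $\Lambda$ spanned by $A-A$. Consider $k$ points of $\Lambda/p\Lambda$ whose mutual distances all equal one non-zero value. Their difference vectors have a Gram matrix of rank at least $k-2$. Hence $k\le7$, and $k\le4$ when $p=3$.

By the Motzkin–Straus theorem [9], two independent, identically distributed vertices of a loopless graph of clique number $k$ are adjacent with probability at most $1-1/k$. Since $\varepsilon<\varepsilon_0$, it follows that $J'=p\mathbb Z_p$.

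Divide $\Lambda/p\Lambda$ by the subspace of vectors in the radical on which $q$ vanishes. Weight the quotient by the distribution of $A$, and join $x$ to $y$ when $q(x-y)=0$. We seek a heavy clique. Every clique spans a totally singular affine subspace.

In b) these subspaces have dimension at most $1$, so Lemma 6 applies. For $p\ge5$ it gives $v\le1.07\sqrt\varepsilon$ and $v\le0.38$. For $p=3$, distinct points are never adjacent, so $v\le\varepsilon$ and the same bounds hold. Therefore
$$\ell(v)=\frac{\sqrt2\,v}{1+\sqrt{1-v}}<0.85\sqrt\varepsilon.$$

In a) the subspaces have dimension at most $2$. Choose a point $y$ whose non-neighbours have weight at most $\varepsilon$. The graph on the other neighbours of $y$ satisfies the hypothesis of Lemma 6, because three distinct points over $\mathbb F_2$ span a plane. Adding $y$ to a heaviest clique of this graph gives
$$v\le\varepsilon+\sqrt{2\varepsilon}\le\tfrac58\sqrt{8\varepsilon}.$$
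Since $\ell(5/8)<0.429$, we get $\ell(v)<0.429(8\varepsilon)^{2/5}<\varepsilon^{2/5}$.

In c), fix $\lambda\in J'$. By (1), the matrix $(q(x-y)-\lambda\bmod p)_{x\in A,\,y\in B}$ has rank at most $7$. A proportion $\varepsilon$ of its entries is non-zero. Delete the rows in which this proportion exceeds $\sqrt{\varepsilon/7}$. At most seven of the remaining rows span all of them; delete the columns in which any of these is non-zero. What is left is a zero matrix, and
$$v\le\sqrt{7\varepsilon}\le0.331\sqrt{64\varepsilon}.$$
Since $\ell(0.331)<0.175$, we get $\ell(v)<0.175(64\varepsilon)^{2/5}<\varepsilon^{2/5}$. This proves (7) in all cases.

**Step 3.** Let $\varepsilon\ge\varepsilon_0$. Rescale by Lemma 5d. We must show that $|\Delta|\ge\tau$. By (3), we have $\tau<1.75$ in a), $\tau\le8/3$ in b), and $\tau<1.6$ in c).

If $f=0$, then $|\Delta|\ge K\mu>\tau$. So let $f\ge1$. If $\tau\le1$, then $|\Delta|\ge\tau$, and equality requires that $\mu=\mu_*$ and that $\Delta$ is one coset. By Step 1 this is impossible in b). In the non-split case of a), it makes $A$ a coset of an even lattice of measure $1/2$.

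Assume now that $\tau>1$. We show that $|\Delta|>\tau$. By Step 1, $J$ now has measure greater than $1$. Together with Lemma 5b, this shows that the mass $Z_1$ outside a given heavy coset satisfies
$$Z_1\ge\max\big(\varepsilon_0\mu,\ (1-1/p)(\mu-1)\big).$$

Let $n=5$. By (5), $|\Delta|\ge1+\min(1,Z_1^{2/5})$. With $s=1/\tau$ it is enough to verify that
$$\max\big(\varepsilon_0\mu_*,\ (1-1/p)(\mu_*-s^{5/2})\big)>(1-s)^{5/2}.$$
The first term suffices for $s\ge0.671$ in a), and for $s\ge0.84$ in c). The remaining ranges are covered by
$$s^{5/2}+2(1-s)^{5/2}<\tfrac12\quad(0.57\le s\le0.671),$$
$$s^{5/2}+\tfrac32(1-s)^{5/2}<\tfrac23\quad(0.6\le s\le0.84).$$
By convexity these need only be checked at the endpoints. There the left sides are below $0.488,\ 0.494$ and $0.431,\ 0.663$, respectively.

Finally let $n=4$, so that $\mu=\tau^2/2$. By (3), $K\varepsilon_0>1/2$ and $K(1-2/p)\ge3/4$. If $f=1$, then
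$$|\Delta|\ge1+K\varepsilon_0\mu>1+\tau^2/4\ge\tau.$$
The only other case with $f\le\tau$ is $f=2\le\tau$. Lemma 5c then gives $KZ\ge\frac32(\tau-2)$. Hence $|\Delta|>\tau$, unless $p=3$, $\mu=2$ and $Z=0$.

In that event $\Delta$ consists of $\mathbb Z_3$ and one more coset. The former has mass at most $\mu\{q\in\mathbb Z_3\}=1/3$. The latter has mass at most $4/3$, by Lemma 5b. This contradicts $\mu=2$. □

## 8. The proof of Theorem 2

*Proof of Theorem 2.* We start from one prime and add the others by Lemma 4. Unless stated otherwise, we use $\beta=1$ from Proposition 2.

Suppose that $n$ is odd and $V_2$ is non-split, or that $n=4$ and $V_2$ is anisotropic. Start from $p=2$, where Proposition 3c or 5a gives the constant $\rho_n$. This proves the inequality.

If equality holds, Lemma 4 and Proposition 2 show that all non-empty fibres at the last prime added are one and the same coset of a rescaled unimodular lattice. Removing the odd primes in turn, we find that $A$ is a product. Its factor at $2$ is described by Proposition 3c or 5a.

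It remains to show that the inequality is strict for all other $V$. Let $n$ be odd and $V_2$ split. By Lemma 1a there is an odd prime $p$ for which $V_p$ is non-split, and hence not good. Start from $2$, using Proposition 3a or 5a, and add $p$, using Proposition 4 or 5c. The resulting constants are
$$2^{1/3}\cdot1.16>1.461>\rho_3,\qquad2^{1/5}(3/2)^{2/5}=(9/2)^{1/5}>\rho_5.$$

Let $n=4$, and consider the remaining cases of Lemma 1b. In case (ii) start from the odd prime in question. By Proposition 5b and the last assertion of Lemma 4, the inequality is strict. In case (iii) start from $2$, where Proposition 3b gives $8^{1/4}>\rho_4$. In case (iv) start from $2$ with the constant $\rho_4$. Equality would force $V_3$ to be good, by Lemma 4 and Proposition 2. □

## 9. Proofs of Lemmas 2 and 3

*Proof of Lemma 2.* The terms with $v=v'$ contribute $O(R^n)$. For fixed $u=v-v'\ne0$, the solutions $v$ lie in a hyperplane orthogonal to $u$. Let $H_u$ be the lattice generated by the vectors of $L\cap u^\perp$ of length at most $2R$, and let $r$ be its rank. The number of solutions is then $O(R^r/\operatorname{covol}H_u)$. These covolumes are bounded below.

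The $u$ with $r\le n-3$ contribute $O(R^{2n-3})$.

Let $r=n-2$ and fix $C$. The $u$ with $\operatorname{covol}H_u>C$ contribute $O(R^{2n-2}/C)$. Only finitely many sublattices have covolume at most $C$, and each is orthogonal to $O(R^2)$ of the vectors $u$. These contribute $O_C(R^n)$. So the total for $r=n-2$ is $o(R^{2n-2})$.

If $r=n-1$, then $u$ is a multiple of a primitive vector $u_0\in L$ which has the direction of a primitive vector $u_0^*\in L^*$. Moreover $\operatorname{covol}H_u\gg\|u_0^*\|$. We claim that the $u_0$ that occur lie in finitely many proper subspaces.

If $L$ is similar to an even lattice, we may assume that it is even. Then $u\cdot(v+v'+2t)=0$ forces $u\cdot t\in\mathbb Q$. Since $t\notin\mathbb QL$, this defines a proper subspace of $\mathbb QL$.

Otherwise the subspaces $\mathbb QL\cap c\,\mathbb QL^*$, for $c\in\mathbb R^\times/\mathbb Q^\times$, are all proper. They are also independent. For take a minimal linear relation between vectors $c_iv_i$ belonging to different classes, with $v_i\in\mathbb QL^*$. Up to a scalar it is rational both as a relation between the $c_iv_i$ and as a relation between the $v_i$. This makes $c_i/c_j$ rational, which is absurd. So at most $n$ of the subspaces are non-zero, and the claim follows.

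There are thus $O(R^{n-1})$ vectors $u_0$ to consider, and $u_0\mapsto u_0^*$ is injective. Any $N$ distinct non-zero vectors of a fixed lattice satisfy $\sum\|w\|^{-2}\ll N^{1-2/n}$. By Cauchy's inequality the remaining contribution is
$$\ll R^n\sum_{u_0}\frac1{\|u_0\|\,\|u_0^*\|}\ll R^{\,n+(n-1)(n-2)/n}=o(R^{2n-2}).\qquad\square$$

*Proof of Lemma 3.* We use the circle method in mean square. Put
$$r(m)=\sum_{q(u)=m}\gamma(u),\qquad S(t)=\sum_mr(m)e(mt)e^{-m/Y}.$$
By Dirichlet's theorem, $t=a/k+\beta$ with $(a,k)=1$, $k\le\sqrt Y$ and $|\beta|\le1/(k\sqrt Y)$. Put $w=1-2\pi i\beta Y$ and $c=(2\pi)^{n/2}/\operatorname{covol}\Lambda$. Poisson summation gives
$$S(t)=c\,(Y/w)^{n/2}\int\sum_{v\in\Lambda^*}G(a/k,v)\exp\Big(-\frac{2\pi^2Y\|\xi-v/k\|^2}w\Big)\,d\nu(\xi),$$
where
$$G(a/k,v)=k^{-n}\sum_{u\in\Lambda/k\Lambda}e\Big(\frac{aq(u)+v\cdot u}k\Big)\ll_\Lambda k^{-n/2}.$$
Since $\operatorname{Re}(Y/w)\gg k^2$, it follows that
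$$S(t)\ll Y^{n/2}\big(k(1+Y|\beta|)\big)^{-n/2}. \tag{8}$$

For fixed $k$ and bounded $\beta Y$, the inner sum tends to $G(a/k,k\xi)$ if $k\xi\in\Lambda^*$, and to $0$ otherwise. By dominated convergence, uniformly for bounded $\beta Y$,
$$S(t)=c\,(Y/w)^{n/2}\big(G(a/k)+o(1)\big),\qquad G(a/k)=\int_{\overline\Lambda}\gamma_0(u)\,e(aq(u)/k)\,du. \tag{9}$$

The numbers $G(a/k)\ll k^{-n/2}$ are square summable. So the image of $\gamma_0\,du$ under $q$ has a density $\Phi\in L^2(\widehat{\mathbb Z})$, which is the $L^2$ limit of the periodic functions
$$\Phi_T(m)=\sum_{k\le T}\ \sum_{\substack{a\bmod k\\(a,k)=1}}G(a/k)\,e(-am/k).$$

Put $r_T(m)=c\,m^{n/2-1}\Phi_T(m)/\Gamma(n/2)$. Up to $O_T(1)$, its generating function is the sum of the main terms in (9) with $k\le T$. Use (9) on the arcs $k\le T$, $|\beta|\le T/Y$, and (8) elsewhere. Parseval's identity gives, for fixed $T$ and $Y\to\infty$,
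$$\sum_m|r(m)-r_T(m)|^2e^{-2m/Y}\ll Y^{n-1}\big(T^{-1}+o(1)\big).$$
Fix $\epsilon>0$ and restrict the sum to those $m\in(\epsilon Y,Y]$ with $r(m)=0$. We find that $\{m:r(m)\ne0\}$ has lower density at least
$$\operatorname{meas}\{|\Phi_T|>\epsilon\}-\epsilon-O_\epsilon(1/T).$$
Letting $T\to\infty$ and then $\epsilon\to0$ yields the lower bound $\operatorname{meas}\{\Phi>0\}$.

It remains to show that $\Phi>0$ almost everywhere on $q(U)$. We may assume that $U=\prod U_p$, with $U_p=\Lambda_p$ for almost all $p$. Let $g_p$ be the density of the distribution of $q$ on $U_p$. It is positive on $q(U_p)\setminus\{0\}$, since $q$ is a submersion away from $0$.

For almost all $p$, the function $g_p$ is the density belonging to the pair $(\Lambda_p,\Lambda_p)$. By the proof of Lemma 5 it has mean $1$ and variance $O(p^{-2})$. The $g_p$ are independent, so $\sum(g_p-1)$ and $\sum(g_p-1)^2$ converge almost everywhere. Hence $\prod g_p$ converges in $L^2$ and almost everywhere, and its limit is positive almost everywhere on $q(U)$. This limit is the density of the distribution of $q$ on $U$. Since $\gamma_0\ge0$ everywhere and $\min_U\gamma_0>0$, the function $\Phi$ is at least a positive multiple of it. □

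## References

[1] J.H. Conway and N.J.A. Sloane, Lattices with few distances, *J. Number Theory* **39** (1991), 75–90.

[2] J.H. Conway and N.J.A. Sloane, *Sphere packings, lattices and groups*, third edition, Springer, New York, 1999.

[3] P. Erdős, On sets of distances of $n$ points, *Amer. Math. Monthly* **53** (1946), 248–250.

[4] H. Furstenberg, Y. Katznelson and B. Weiss, Ergodic theory and configurations in sets of positive density, in *Mathematics of Ramsey theory*, Springer, Berlin, 1990, 184–198.

[5] A. Iosevich and M. Rudnev, Erdős distance problem in vector spaces over finite fields, *Trans. Amer. Math. Soc.* **359** (2007), 6127–6142.

[6] Á. Magyar, On distance sets of large sets of integer points, *Israel J. Math.* **164** (2008), 251–263.

[7] P. Moree and R. Osburn, Two-dimensional lattices with few distances, *Enseign. Math.* **52** (2006), 361–380; arXiv:math/0604163.

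[8] L. Moser, On the different distances determined by $n$ points, *Amer. Math. Monthly* **59** (1952), 85–91.

[9] T.S. Motzkin and E.G. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* **17** (1965), 533–540.

[10] O.T. O'Meara, *Introduction to quadratic forms*, Springer, Berlin, 1963.

[11] OpenAI, The higher-dimensional Erdős distinct-distances conjecture, preprint, 2026, github.com/openai/math.

[12] E.A. Palsson and J.-A. Wang, On densities in the Erdős–Falconer distance problems over the integers, arXiv:2610.10665.

[13] T. Pham and B. Xue, On the distance problem over finite $p$-adic rings, arXiv:2405.07325.

[14] T. Tao and V. Vu, *Additive combinatorics*, Cambridge University Press, Cambridge, 2006.

[15] J. Tidor, H.-H.H. Yu and D. Zakharov, The Erdős distinct distances problem in $\mathbb R^3$, arXiv:2608.14454.
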